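\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vF}{\mathcal{F}}
\newcommand{\vP}{\mathcal{P}}
\newcommand{\vX}{\mathcal{X}}
\newcommand{\vY}{\mathcal{Y}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\wt}[1]{\widetilde{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Geometric normal subgroups in $\Out(F_n)$]{Geometric normal subgroups in outer automorphism groups of free groups}
\author{Claude}
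\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge4$. We show that a normal subgroup of $\Out(F_n)$ is geometric as soon as it contains one nontrivial element supported on a free factor of rank $n-2$: its automorphism group and its abstract commensurator are both $\Out(F_n)$. This is the free group counterpart of the small support theorems of Brendle-Margalit and McLeay for mapping class groups. The bound is optimal, as we construct normal subgroups that have elements supported in rank $n-1$ and are not geometric. The main step is to show that the least rank of a support controls the direct products of free groups in a normal subgroup.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{outer automorphism group} $\Out(F_n)$ of the free group of rank $n$ is the quotient of $\Aut(F_n)$ by the inner automorphisms. We call a normal subgroup $N$ of $\Out(F_n)$ \emph{geometric} if conjugation defines an isomorphism $\Out(F_n)\to\Aut N$. We also consider the \emph{abstract commensurator} $\Comm N$. This is the group of isomorphisms between finite index subgroups of $N$, taken up to restriction to smaller finite index subgroups.

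Khramtsov \cite{Khr} and Bridson-Vogtmann \cite{BV} showed that $\Out(F_n)$ is itself geometric for $n\ge3$, and Farb-Handel computed its abstract commensurator for $n\ge4$ \cite{FH}. Horbez-Wade extended this to the Torelli group, to the Andreadakis-Johnson filtration and, more generally, to \emph{twist-rich} subgroups \cite{HW}; see also Hensel-Horbez-Wade \cite{HHW} and Bridson-Wade \cite{BW2}. Twist-richness asks for a supply of twists at every nonabelian vertex group of every free splitting, including those of rank two. Some hypothesis is needed, since Dahmani-Guirardel-Osin found normal subgroups that are free \cite{DGO}.

For mapping class groups a single element is enough. Building on work of Ivanov \cite{Iva}, Brendle-Margalit proved that a normal subgroup is geometric if one of its nontrivial elements is supported on less than about a third of a closed surface \cite{BM}. McLeay obtained a theorem of the same kind for punctured surfaces, phrased in terms of elements of minimal support \cite{McL}. Brendle-Margalit propose extending Ivanov's metaconjecture, of which these theorems are instances, from surfaces to other spaces \cite[Section 1]{BM}; see also \cite{Mar}. In this paper we prove the small support theorem for $\Out(F_n)$ and determine exactly how small the support must be.

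\subsection{Main theorem on geometric normal subgroups}

An element of $\Out(F_n)$ is \emph{supported} on a free factor $A$ if, for some decomposition $F_n=A*B$, it has a representative that preserves $A$ and is the identity on $B$.

\begin{main}\label{main}
Let $n\ge4$ and let $N$ be a normal subgroup of $\Out(F_n)$ containing a nontrivial element supported on a free factor of rank at most $n-2$. Then the natural homomorphisms
\[
\Out(F_n)\to\Aut N\to\Comm N
\]
are isomorphisms. More generally, let $N'$ be any normal subgroup of $\Out(F_{n'})$, where $n'\ge2$, and let $\alpha$ be an isomorphism from a finite index subgroup of $N$ to a finite index subgroup of $N'$. Then $n'=n$, and $\alpha$ is conjugation by a unique element of $\Out(F_n)$.
\end{main}

In particular, $N$ is not isomorphic to any other normal subgroup of any $\Out(F_{n'})$; compare the corollary of L. Chen in \cite{BM}. By Lemma \ref{support}, the hypothesis holds whenever an infinite order element of $N$ preserves a free splitting whose quotient graph is a rose with two petals. We give two applications.

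\subsection*{Normal closures}
The theorem needs no knowledge of $N$ beyond one element, so it applies to normal closures.

\begin{cor}
Let $n\ge4$. Extend any nontrivial automorphism of $F_{n-2}$ to $F_n=F_{n-2}*F_2$ by the identity. The normal closure of its class in $\Out(F_n)$ is geometric.
\end{cor}

\subsection*{Kernels of linear representations}
A theorem of Formanek-Procesi \cite{FP} supplies the required element in the following case; see Section \ref{section_linear}.

\begin{cor}\label{linear}
Let $n\ge4$ and let $N$ be the kernel of a finite dimensional representation of $\Out(F_n)$ over a field. Then $\Aut N\cong\Comm N\cong\Out(F_n)$.
\end{cor}

\subsection*{The bound on the support is sharp}
For surfaces, Clay-Mangahas-Margalit showed that an element supported on half of the surface can have a right-angled Artin group as its normal closure \cite{CMM}. For free groups this behaviour begins only in rank $n-1$.

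\begin{main}\label{sharp}
For each $n\ge4$ there is a normal subgroup $N$ of $\Out(F_n)$ that contains a nontrivial element supported on a free factor of rank $n-1$ and is a free product of copies of $F_\infty\times F_\infty$. The group $\Aut N$ is uncountable, so $N$ is not geometric.
\end{main}

\subsection{Main theorem on direct products}

We take our strategy from Brendle-Margalit and McLeay. One starts with an element of minimal support, uses commutators to produce subgroups of $N$ with known supports, recognises these through their centralisers, and obtains an action of $\Comm N$ on a rigid complex. On a surface, the recognition step rests on the relation between commutation and disjointness. This is not available for free groups: the automorphisms $b\mapsto wb$ and $b\mapsto bw'$ of $A*\langle b\rangle$ commute for all $w,w'\in A$. We replace it by a count of commuting free subgroups.

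\subsection*{Minimal supports}
For a nontrivial normal subgroup $N$ of $\Out(F_n)$, let $k(N)$ be the least $k\ge2$ such that $N$ has a nontrivial element supported on a free factor of rank $k$. The \emph{depth} of $N$ is
\[
d(N):=n-k(N).
\]
The hypothesis of Theorem \ref{main} is that $d(N)\ge2$. Twist-rich normal subgroups have $k(N)=2$, and the groups in Theorem \ref{sharp} have $k(N)=n-1$. We do not determine which intermediate values occur.

\subsection*{Roses and twists}
A \emph{$d$-rose} is the splitting of $F_n=A*\langle b_1,\dots,b_d\rangle$ as a graph of groups with one vertex group $A$, trivial edge groups, and one loop, or \emph{petal}, for each $b_i$. The \emph{twists} about its $2d$ half-edges are the classes of $b_i\mapsto c^{-1}b_i$ and $b_i\mapsto b_ic$, for $c\in A$.

\subsection*{Families}
A \emph{family} in a group is a list $P_1,\dots,P_r$ of pairwise commuting nonabelian free subgroups, which we call its \emph{factors}. The factors generate their direct product. To \emph{shrink} a family is to replace each factor by a nonabelian subgroup of itself.

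\begin{main}\label{products}
Let $n\ge2$ and let $N$ be a nontrivial normal subgroup of $\Out(F_n)$ of depth $d$.
\begin{enumerate}
\item There is a family in $N$ with $2d$ factors, and no family in $N$ has more than $2d+1$.
\item Suppose that $d\ge1$ and that $P_1,\dots,P_{2d}$ is a family in $N$. After shrinking, the family preserves a $d$-rose with the following property. For all but at most one $j$, the group $N$ contains a nonabelian group of twists about a single half-edge of the rose that commutes with every $P_i$, $i\ne j$.
\end{enumerate}
\end{main}

Direct products of free groups were brought to these problems by Horbez-Wade, who credit the idea to Bridson \cite{HW}. For $N=\Out(F_n)$ the invariant rose is due to Bridson-Wade, who classify products with $2n-4$ factors completely \cite{BW1}. The point of Theorem \ref{products} is that $2d$ is allowed to be much smaller than $2n-4$. Minimality of the support takes the place of maximality of the product in $\Out(F_n)$.

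\subsection*{Outline of the paper}
Section \ref{section_prelim} collects facts about twists and their centralisers. In Section \ref{section_splittings} we show that a family preserves a free splitting, possibly after one factor is discarded. Section \ref{section_counting} applies this inductively to vertex groups and proves Theorem \ref{products}. We deduce Theorem \ref{main} in Section \ref{section_normal}. The examples of Theorem \ref{sharp} are built in Section \ref{section_sharp}.

\section{Preliminary results}\label{section_prelim}

Throughout this section $F$ is a free group of finite rank $n\ge2$. We identify $F$ with $\Inn(F)$ by $g\mapsto\ad_g$.

\subsection{Free splittings}

A \emph{free splitting} of $F$ is a minimal action on a simplicial tree $S$, without inversions and with trivial edge stabilisers, up to equivariant homeomorphism. The action on a point is the \emph{trivial} splitting, which we regard as a $0$-rose. The stabiliser $G_v$ of a vertex $v$ is a free factor, and we call $v$ \emph{large} if $G_v$ is nonabelian. A \emph{half-edge at $v$} is an edge directed away from $v$. Unless we say otherwise, vertices, edges and half-edges are counted modulo $F$.

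Let $\Out^0(S)$ be the group of outer automorphisms that preserve $S$ and act trivially on the graph $S/F$. Its preimage in $\Aut(F)$ acts on $S$, extending the action of $F$. If $h$ is a half-edge at $v$ then each element of $\Out^0(S)$ has a unique representative fixing $h$. Restricting this representative to $G_v$ gives a homomorphism
\[
\rho_h:\Out^0(S)\to\Aut(G_v).
\]
The induced homomorphism $\rho_v:\Out^0(S)\to\Out(G_v)$ does not depend on $h$. For the trivial splitting we let $\rho_v$ be the identity.

Levitt's description of $\Out^0(S)$ gives the following two facts \cite[Sections 2 and 3]{Lev}.
\begin{enumerate}[label=(L\arabic*)]
\item For each half-edge $h$ at $v$ there is a \emph{twist} homomorphism $\tau_h:G_v\to\Out^0(S)$. It satisfies $\rho_h(\tau_h(c))=\ad_c$, and $\rho_{h'}(\tau_h(c))=1$ if $h'$ is not in the orbit of $h$. For $\phi\in\Out^0(S)$ we have
\begin{equation}\label{conj}
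\phi\,\tau_h(c)\,\phi^{-1}=\tau_h\big(\rho_h(\phi)(c)\big),\qquad\text{so}\qquad
[\phi,\tau_h(c)]=\tau_h\big(\rho_h(\phi)(c)\,c^{-1}\big).
\end{equation}
\item Let $S$ be nontrivial. The intersection of the kernels of the $\rho_h$, over all half-edges at large vertices, is virtually abelian. It is trivial if $S$ is a rose with a large vertex.
\end{enumerate}
For a rose with vertex $v$, we use the half-edges $[v,b_i^{\pm1}v]$ as orbit representatives. Their twists are the ones in the introduction.

\subsection*{Blow-ups}
Let $H\le\Out^0(S)$, and let $R$ be a free splitting of $G_v$ with $\rho_v(H)\le\Out^0(R)$. Each half-edge $h$ at $v$ gives an action of $H$ on $R$ through $\rho_h$. Suppose that for one $h$ in each orbit we choose a point $p_h\in R$ fixed by $\rho_h(H)$. Replace $v$ by $R$, attach $h$ at $p_h$, and extend equivariantly. The result is a free splitting $S'$ with $H\le\Out^0(S')$, which we call a \emph{blow-up of $S$ by $R$}. The vertices coming from $R$ are the \emph{new} vertices.

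\begin{lem}\label{rose}
Let $H\le\Out^0(S)$. If $\rho_h(H)=1$ for every half-edge $h$ whose origin is outside the orbit of $v$, then $H\le\Out^0(S')$ for a rose $S'$ with vertex group $G_v$.
\end{lem}

\begin{proof}
Blow up every other vertex by a Cayley tree of its stabiliser, with any attaching points. Then collapse a maximal tree in the quotient graph.
\end{proof}

\subsection{Supports and commutators}

The next lemma is our version of the commutator argument in \cite[Section 6]{BM}.

\begin{lem}\label{support}
Let $N$ be a nontrivial normal subgroup of $\Out(F)$, and let $h$ be a half-edge at a large vertex $v$ of a free splitting $S$.
\begin{enumerate}
\item If $\rho_h$ is nontrivial on $N\cap\Out^0(S)$ then $\rk G_v\ge k(N)$.
\item If $S$ is a rose and $\rk G_v\ge k(N)$, then $K=\{c\in G_v:\tau_h(c)\in N\}$ is a nontrivial normal subgroup of $G_v$ that does not depend on $h$.
\end{enumerate}
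\end{lem}

\begin{proof}
For a rose, $K$ is normal by \eqref{conj}. It does not depend on $h$ because we may conjugate by automorphisms that permute and invert the $b_i$.

For (1), formula \eqref{conj} gives a nontrivial twist about $h$ in $N$. By Lemma \ref{rose} this twist lies in $\Out^0(S')$ for a nontrivial rose $S'$ with vertex group $G_v$. By (L2) and \eqref{conj}, the group $K$ for $S'$ contains an element $c\ne1$. The product of the twists by $c$ about all the half-edges of $S'$ is represented by the automorphism that is $\ad_c$ on $G_v$ and fixes every $b_i$. This is a nontrivial element of $N$ supported on $G_v$.

For (2), normality gives a nontrivial $\phi\in N$ with a representative that preserves $G_v$ and fixes every $b_i$. Then $\rho_h(\phi)\ne1$, so $K\ne1$ by \eqref{conj}.
\end{proof}

\subsection{Centralisers of twists}

Assume that $n\ge3$. An \emph{oriented $1$-rose} $e$ is a $1$-rose with a choice of one of its two half-edges, and $\bar e$ denotes the other choice. We write $\rho_e$ and $\tau_e$ for the associated maps and $\Tw(e)$ for the image of $\tau_e$. Thus $\Tw(e)\cong F_{n-1}$. By (L1) and (L2) we have $\ker\rho_e=\Tw(\bar e)$ and $\Tw(e)\cap\Tw(\bar e)=1$. A half-edge $h$ of a rose determines an oriented $1$-rose $e(h)$ by collapsing the other petals, and twists about $h$ lie in $\Tw(e(h))$.

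\begin{lem}\label{centraliser}
Let $e$ be an oriented $1$-rose with vertex group $B$.
\begin{enumerate}
\item If $L\le B$ is nonabelian, then $e$ is the only oriented $1$-rose whose twist group contains $\tau_e(L)$. The centraliser of $\tau_e(L)$ in $\Out(F)$ consists of those $\phi\in\Out^0(e)$ for which $\rho_e(\phi)$ fixes $L$ pointwise.
\item Let $\Gamma$ have finite index in a normal subgroup of $\Out(F)$. The centraliser in $\Out(F)$ of a nontrivial normal subgroup of $\Gamma\cap\Tw(e)$ is $\Tw(\bar e)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $F=B*\langle b\rangle$, so that $\tau_e(w)$ is $b\mapsto bw$. We claim that the conjugacy classes fixed by $\tau_e(L)$ are exactly those that meet $B$. Up to inversion, any other class has a cyclic normal form $b^{\epsilon_1}g_1\cdots b^{\epsilon_m}g_m$ with $\epsilon_1=1$, where $\epsilon_i=\pm1$, $g_i\in B$, and $g_i\ne1$ if $\epsilon_{i+1}=-\epsilon_i$. This form is unique up to cyclic permutation. Applying $\tau_e(w)$ gives another normal form, in which $g_1$ has become $wg_1$ or, with $g_1\ne1$, has become $wg_1w^{-1}$. This takes infinitely many values as $w$ ranges over $L$, which proves the claim.

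So $\tau_e(L)$ determines the conjugacy class of $B$, and hence the $1$-rose. It determines the orientation because $\Tw(e)\cap\Tw(\bar e)=1$. Its centraliser therefore lies in $\Out^0(e)$, and (1) follows from \eqref{conj}.

If an automorphism $\Phi$ of $B$ fixes a nonabelian subgroup $M$ pointwise and $g$ normalises $M$, then $g^{-1}\Phi(g)$ centralises $M$, so $\Phi(g)=g$. Also, if $\Phi$ fixes a nontrivial power of $g$ then it fixes $g$. The subgroup in (2) is joined to $\Tw(e)$ by a chain of normal and finite index inclusions, and so it is nonabelian. By (1) and these two remarks, its centraliser is $\ker\rho_e$.
\end{proof}

We need groups of twists whose centralisers stay small under shrinking. The construction uses the strictly minimal words of Kapovich-Schupp-Shpilrain \cite{KSS}.

\begin{lem}\label{generic}
Let $A$ be free of finite rank $a\ge2$. Every nontrivial normal subgroup $K$ of $A$ contains a nonabelian subgroup $L$ such that the conjugacy class of each nontrivial element of $L$ has finite stabiliser in $\Out(A)$.
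\end{lem}

\begin{proof}
The Whitehead graph of a cyclic word has the $2a$ letters as vertices, and an edge $\{x,y^{-1}\}$ for each subword $xy$. The directed graph on the letters with an arc $x\to y$ whenever $y\ne x^{-1}$ is Eulerian. An Euler circuit spells a cyclically reduced word $z$ whose Whitehead graph is complete, with all multiplicities equal.

Choose $w\in K$ not commuting with $z$, and let $H=\langle z^M,wz^Mw^{-1}\rangle$. For large $M$ this group is free of rank two. When a cyclically reduced word in its generators is cyclically reduced in $A$, the cancellation at each change of generator is bounded independently of $M$. So for every nontrivial $u\in H$, the proportions of the edges in the Whitehead graph of $u$ are within $O(1/M)$ of being equal, uniformly in $u$.

A Whitehead automorphism $(X,x)$ changes the cyclic length of $u$ by the number of edges leaving $X$ minus the valence of $x$ \cite[Section I.4]{LS}. For the complete graph this is $|X|(2a-|X|)-(2a-1)$. It is positive unless $|X|$ is $1$ or $2a-1$, in which case the automorphism is inner. Hence for large $M$ every non-inner automorphism $(X,x)$ lengthens every such $u$, and also its images under signed permutations of the basis. By peak reduction \cite[Proposition I.4.17]{LS}, an automorphism fixing the class of $u$ is a product of Whitehead automorphisms along which the length never exceeds that of $u$. It is therefore a signed permutation in $\Out(A)$.

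Finally, $L=H\cap K$ is normal in $H$ and contains $[z^M,w]\ne1$, so it is nonabelian.
\end{proof}

\subsection{Families acting on trees}

A homomorphism defined on a factor of a family is trivial or injective after shrinking, since a nontrivial kernel is nonabelian. There is a similar dichotomy for actions.

\begin{lem}\label{tree}
Suppose the group generated by a family acts on a simplicial tree without inversions. After shrinking, each factor either acts freely or fixes a vertex. If a nonabelian group acts freely on the tree, then every isometry commuting with it fixes its minimal subtree pointwise.
\end{lem}

\begin{proof}
If a factor has two hyperbolic elements whose axes share no end, then large powers of them generate a nonabelian group acting freely. Otherwise a subgroup of index at most two fixes a vertex or an end. Its commutator subgroup consists of elliptic elements, so any finitely generated subgroup of that fixes a vertex.

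An isometry commuting with a group fixes the ends of all its axes. There are at least three such ends for a nonabelian group acting freely, so the isometry fixes their convex hull.
\end{proof}

\subsection{Two theorems of Horbez-Wade}

Let $\vX_n$ be the graph whose vertices are the $1$-roses of $F_n$, with an edge between the two petals of each $2$-rose. We will use the following results \cite[Sections 3 and 6]{HW}.

\begin{thm}[Horbez-Wade]\label{HWgraph}
For $n\ge3$ the natural homomorphism $\Out(F_n)\to\Aut\vX_n$ is an isomorphism.
\end{thm}

\begin{thm}[Horbez-Wade]\label{HWrank}
For $a\ge2$ a family in $\Aut(F_a)$ has at most $2a-3$ factors.
\end{thm}

\section{Invariant free splittings}\label{section_splittings}

The aim of this section is to find a free splitting preserved by most of a family. No normal subgroup is involved yet.

\subsection*{Blocked half-edges}
Let $H\le\Out^0(S)$. A half-edge $h$ at $v$ is \emph{blocked} for $H$ if $\rho_h(H)$ fixes a nontrivial element of $G_v$, and \emph{open} otherwise. We use the same terms for a family, taking $H$ to be the group it generates. A blocked half-edge stays blocked when we shrink or discard factors.

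\begin{prop}\label{alternative}
Let $A$ be free of rank $a$, and let $P_1,\dots,P_r$ be a family in $\Out(A)$ with $r\ge2$. After shrinking, one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The family lies in $\Out^0(R)$ for a free splitting $R$ with one edge.
\item There are an index $j$, an element $\phi\in P_j$, and a nontrivial free splitting $R$ such that $Q=\langle P_i:i\ne j\rangle$ lies in $\Out^0(R)$, and:
\begin{enumerate}[label=(\alph*)]
\item every half-edge at a large vertex of $R$ is blocked for $Q$;
\item $\sum_u(\rk G_u-1)\le a-3$, where the sum is over the large vertices of $R$;
\item if a nonabelian subgroup of the preimage $\wt Q\le\Aut(A)$ commutes with a representative of $\phi$, then it does not act freely on $R$.
\end{enumerate}
\end{enumerate}
\end{prop}

The first part of the proof follows Horbez-Wade \cite{HW}. The covering by fixed subtrees is an idea of Guirardel-Levitt, which is used to produce invariant splittings in \cite[Section 6]{GH2} and \cite[Section 5]{HW}. We give the construction in full because we need (a), (b) and (c).

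\subsection{Arational trees}

A \emph{free factor system} $\vF$ is the set of conjugacy classes of the nontrivial proper factors $A_i$ in a decomposition $A=A_1*\dots*A_p*F_q$; we allow $p=0$. Assume $a\ge3$. Then $\vF$ is \emph{sporadic} if $p+q=2$, and in that case it is the system of vertex groups of a unique one-edge free splitting. Otherwise $p+q\ge3$. A subgroup is \emph{peripheral} if it is conjugate into some $A_i$. A \emph{relative} free splitting is a nontrivial one in which every $A_i$ is elliptic. It is a \emph{Grushko tree} if all its nontrivial vertex groups are peripheral. A \emph{proper relative factor} is a nontrivial, nonperipheral vertex group of a relative free splitting.

For nonsporadic $\vF$, the relative free factor graph is a hyperbolic graph whose vertices are the relative free splittings \cite{GH2}. Let $H\le\Out(A)$ preserve each class in $\vF$. We use the following results.
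\begin{enumerate}[label=(A\arabic*)]
\item Either $H$ virtually preserves the conjugacy class of a proper relative factor, or $H$ contains an element that is loxodromic on this graph \cite[Theorems 1 and 5]{GH2}.
\item If $H$ fixes a point of the boundary of this graph, then a finite index subgroup of $H$ fixes the homothety class of an \emph{arational} $\mathbb R$-tree $T$ \cite[Proposition 2.2]{HW}.
\item An arational tree $T$ is minimal, with dense orbits and trivial arc stabilisers. Peripheral subgroups are elliptic in $T$, and each proper relative factor has a nondegenerate simplicial minimal subtree. Moreover $T$ is \emph{mixing}: any arc is covered by finitely many translates of any nondegenerate arc \cite{Rey,Hor}; see \cite[Section 11]{GH1}.
\item Either all nontrivial point stabilisers of $T$ are peripheral, or $T$ is an arational surface tree \cite{Rey,Hor}; see \cite[Section 11]{GH1}. In the second case, nonperipheral point stabilisers are cyclic. Every arc is then covered by finitely many translates of a subtree $T_\Sigma$ dual to an arational foliation of a surface, and distinct translates meet only at points with peripheral stabiliser.
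\end{enumerate}

A \emph{transverse covering} of $T$ is an invariant collection $\vY$ of nondegenerate closed subtrees, any two of which share at most one point, such that every arc is covered by finitely many members. Its \emph{skeleton} has a vertex for each $Y\in\vY$, a vertex for each point $x$ lying in at least two members, and an edge whenever $x\in Y$. The skeleton is a minimal simplicial $A$-tree \cite[Section 4]{Gui04}. The tree $T_\Sigma$ in (A4) is indecomposable, and so it lies in a single member of any transverse covering \cite[Section 1]{Gui08}.

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{alternative}]
We have $a\ge3$, since $\Out(F_2)$ is virtually free. Let $P$ be the group generated by the family, and let $\vF$ be maximal among free factor systems with finite $P$-orbit. After passing to finite index subgroups of the factors, $P$ preserves each class in $\vF$. If $\vF$ is sporadic then (i) holds after shrinking. Assume that it is not.

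\smallskip\noindent\emph{Step 1: an invariant $\mathbb R$-tree.}
By maximality of $\vF$ and (A1), there is a loxodromic element $\phi_1\cdots\phi_r$ with $\phi_i\in P_i$. The abelian group generated by the $\phi_i$ fixes its attracting point, and the Busemann quasimorphism at that point is a homomorphism on this group. So some $\phi=\phi_j$ is loxodromic. The group $Q$ fixes the attracting point of $\phi$.

By (A2), after replacing $\phi$ by a power and shrinking the other factors, both $\phi$ and $Q$ fix the homothety class of an arational tree $T$. Replacing the factors of $Q$ by finitely generated subgroups of their commutator subgroups, we may assume that $Q$ is finitely generated and that $\wt Q$ acts on $T$ by isometries. There are finitely many $A$-orbits of directions at branch points of $T$ \cite{GL}, so we may assume that $\wt Q$ preserves each of them.

\smallskip\noindent\emph{Step 2: a covering by fixed subtrees.}
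Let $Q_0\le\wt Q$ be the stabiliser of a direction at a branch point. An isometry fixing a direction fixes an arc in that direction, and arc stabilisers in $A$ are trivial. So $Q_0$ maps isomorphically onto $Q$. As it is finitely generated, its fixed subtree $Y$ is nondegenerate.

The pointwise stabiliser in $\wt Q$ of an arc injects into $Q$. For an arc in $Y$ it therefore equals $Q_0$. If $g\in A$ and $gY\cap Y$ contains an arc, it follows that $gQ_0g^{-1}=Q_0$ and $gY=Y$. Since $T$ is mixing, the translates of $Y$ form a transverse covering $\vY$. It is preserved by $\wt Q=AQ_0$.

Let $C$ be the stabiliser of $Y$ in $A$. Then $[C,Q_0]\le A\cap Q_0=1$, so the stabiliser of $Y$ in $\wt Q$ is $C\times Q_0$. Every $C$-orbit in $Y$ is dense. Indeed, any arc of $Y$ is covered by finitely many translates of an arbitrarily short arc of $Y$, and translates that overlap $Y$ in an arc are translates by $C$.

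Let $U$ be the skeleton of $\vY$. A subgroup of $A$ that fixes a point of $T$ fixes a vertex of $U$. We claim that every edge of $U$ has nontrivial stabiliser in $A$. If not, collapsing the other orbits of edges gives a relative free splitting in which $C$ is elliptic. By (A3), the group $C$ then fixes a point of $Y$ or has a simplicial minimal subtree in $Y$. Both contradict the density of its orbits.

We claim also that each point $x\in T$ that is a vertex of $U$ has peripheral stabiliser. Otherwise, by (A4), $x$ lies in only one translate of $T_\Sigma$, and this translate contains an initial segment of every arc from $x$. It lies in one member of $\vY$, which is then the only member containing $x$. This is a contradiction.

\smallskip\noindent\emph{Step 3: the splitting $R$.}
Let $Y_0$ be the minimal subtree of $C$ in some Grushko tree, and let $C\times Q_0$ act on $Y_0$ through $C$. The stabiliser in $A$ of an edge $(Y,x)$ of $U$ is a nontrivial peripheral subgroup of $C$, so it fixes a unique vertex of $Y_0$. Distinct points $x$ give distinct vertices, because a nontrivial peripheral subgroup fixes only one point of $T$. Replace the vertex $Y$ of $U$ by $Y_0$, attach each edge $(Y,x)$ at the corresponding vertex, and extend $\wt Q$-equivariantly. Then collapse all the edges that came from $U$, and call the resulting tree $R$.

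Every edge of $R$ is an $A$-translate of an edge of $Y_0$. Hence $R$ is a nontrivial free splitting, and $Q\le\Out^0(R)$ because $Q_0$ fixes $Y_0$. Each collapsed subtree is the star of a single vertex $x$, so the nontrivial vertex groups of $R$ are peripheral. Each $A_i$ is elliptic in $U$, and therefore in $R$. Thus $R$ is a Grushko tree, and the sum in (b) is $a-p-q\le a-3$.

Let $h$ be a half-edge of $Y_0$ whose origin $y$ gives a large vertex of $R$. Either an edge of $U$ was attached at $y$, or the whole vertex group lies in $C$. In both cases the stabiliser of $y$ in $C$ is nontrivial. The group $Q_0$ fixes $h$ and fixes $C$ pointwise, so $h$ is blocked. This proves (a).

\smallskip\noindent\emph{Step 4: subgroups commuting with $\phi$.}
Representatives of $\phi$ act on $T$ as homotheties of some ratio $\lambda$. If $\lambda=1$, then Steps 2 and 3 apply to a power of $\phi$ in place of $Q$. That power would fix a relative free splitting, which is impossible for a loxodromic element. So $\lambda\ne1$, and any isometry of $T$ commuting with a representative of $\phi$ has translation length zero.

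Let $H$ be a subgroup as in (c). We may assume that it is finitely generated, so it fixes a point $x\in T$. If $x$ is a vertex of $U$ then $H$ fixes a vertex of $R$. Otherwise, after conjugating, $Y$ is the only member of $\vY$ containing $x$, and $H\le C\times Q_0$. The projection of $H$ to $C$ fixes $x$, so it is peripheral or cyclic. Since $H$ acts on $Y_0\subset R$ through this projection, it does not act freely.
\end{proof}

\section{Direct products in normal subgroups}\label{section_counting}

We now prove Theorem \ref{products}. Fix a nontrivial normal subgroup $N$ of $\Out(F_n)$, and write $k=k(N)$ and $d=n-k$. Whenever a family lies in $\Out^0(S)$, we shrink it so that every $\rho_h$ and every $\rho_v$ is trivial or injective on each factor.

\subsection{Occupied half-edges}

Let $P_1,\dots,P_r$ be a family in $N\cap\Out^0(S)$ and let $v$ be a large vertex of $S$.

\subsection*{Active and outer factors}
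A factor is \emph{outer} at $v$ if $\rho_v$ is injective on it. It is \emph{active} at $v$ if it is outer at $v$, or if $\rho_h$ is injective on it for some half-edge $h$ at $v$. If some factor is active at $v$ then $\rk G_v\ge k$. This is Lemma \ref{support}(1) when $S$ is nontrivial, and it is clear otherwise.

\subsection*{Occupying a half-edge}
The factor $P_j$ \emph{occupies} a half-edge $h$ at $v$ if $h$ is blocked for $\langle P_i:i\ne j\rangle$ and open for every nonabelian subgroup of $P_j$. This property is preserved by shrinking. An occupied half-edge is open for the family, and two factors cannot occupy the same half-edge.

\begin{lem}\label{occupy}
Let $P_j$ be a factor of the family.
\begin{enumerate}
\item If $P_j$ is active but not outer at $v$, then it occupies a half-edge at $v$.
\item If $P_j$ occupies a half-edge $h$ at $v$, then $N\cap\tau_h(G_v)$ has a nonabelian subgroup that commutes with every $P_i$, $i\ne j$.
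\end{enumerate}
\end{lem}

\begin{proof}
In (1), some $\rho_h$ embeds $P_j$ in $\Inn(G_v)=G_v$. The other factors commute with $P_j$, so they fix its image pointwise. A nonabelian subgroup of the image has trivial centraliser in $G_v$. So $P_j$ occupies $h$.

For (2), let $C\ne1$ be the subgroup of $G_v$ fixed by all $\rho_h(P_i)$ with $i\ne j$, and let $D=\{c\in C:\tau_h(c)\in N\}$. By \eqref{conj}, the group $\tau_h(D)$ commutes with these $P_i$. Both $C$ and $D$ are invariant under $\rho_h(P_j)$. Again by \eqref{conj}, $D$ contains $\rho_h(\phi)(c)c^{-1}$ for all $\phi\in P_j$ and $c\in C$. As $h$ is open for $P_j$, we have $D\ne1$. If $D$ were cyclic, it would be fixed by a subgroup of index at most two in $P_j$, which is impossible.
\end{proof}

\subsection{Refining a vertex}

A splitting of $G_v$ preserved by the family need not give an invariant blow-up, because a half-edge may have no fixed attaching point. We discard the factors responsible for this. The next lemma shows that each discarded factor takes an open half-edge with it.

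\begin{lem}\label{refine}
Suppose that every factor is active at $v$, that $G_v$ has rank $a$, and that there are at most $m$ open half-edges at $v$. Let $R$ be a nontrivial free splitting of $G_v$ with $\rho_v(P_i)\le\Out^0(R)$ for all $i$. After shrinking, there is a set $J$ of indices with the following properties.
\begin{enumerate}
\item For $j\in J$, the factor $P_j$ occupies a half-edge $h$ at $v$, and acts freely on $R$ through $\rho_h$.
\item The group $Q=\langle P_i:i\notin J\rangle$ lies in $\Out^0(S')$ for a blow-up $S'$ of $S$ by $R$, and each factor of $Q$ is active at a new large vertex.
\item For a new large vertex $u$, let $a_u$ be its rank. Let $m_u$ be the number of half-edges of $S'$ at $u$ that are open for $Q$, and let $\mu_u$ be the number of these that come from $R$. Put $\omega=\sum_u(2a_u-2+\mu_u)$. Then
\[
\sum_u(2a_u-2+m_u)\le\omega+m-|J|.
\]
\item If $R$ has one edge then $\omega\le2a-2$. If in addition $J\ne\emptyset$ then $\omega\le2a-4$.
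\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma \ref{tree} to the action on $R$ through each $\rho_h$. Call $h$ \emph{busy} if some factor acts freely through $\rho_h$, and let $J$ index the factors that act freely through some $\rho_h$.

Suppose $P_j$ acts freely through $\rho_h$, with minimal subtree $Y_h$. The other factors fix $Y_h$ pointwise. This tree contains two edges $\eta$ and $g\eta$ with $1\ne g\in G_v$. Since edge stabilisers are trivial, the other factors fix $g$. On the other hand, an element of $G_v$ fixed by a nonabelian subgroup of $\rho_h(P_j)$ fixes an edge of $R$ by Lemma \ref{tree}, so it is trivial. Hence $P_j$ occupies $h$, which proves (1). In particular, busy half-edges are open, and there are at least $|J|$ of them.

We now choose attaching points. If $h$ is busy, let $p_h$ be the midpoint of an edge of $Y_h$. If $h$ is not busy, the factors commute and each fixes a vertex, so $\rho_h(Q)$ has a nonempty fixed subtree. When $h$ is open, take any $p_h$ in this subtree. When $h$ is blocked, the subtree is invariant under some $g\ne1$ in $G_v$ that is fixed by $\rho_h(Q)$. If $g$ is hyperbolic in $R$, let $p_h$ be the midpoint of an edge of its axis. If $g$ is elliptic, let $p_h$ be the unique vertex that it fixes; then $h$ is still blocked in $S'$.

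A half-edge of $S$ that contributes to some $m_u$ is therefore open and not busy. There are at most $m-|J|$ of these, which proves (3).

Let $i\notin J$. If $P_i$ is outer at $v$, then it is active at a new large vertex by (L2) applied to $R$. Otherwise some $\rho_h$ embeds $P_i$ in $\Inn(G_v)=G_v$. The image is a nonabelian group fixing $p_h$, so $p_h$ is a large vertex and $P_i$ is active there. This proves (2).

If $R$ has one edge, then $\sum_u(2a_u-2)=2a-4$ and $R$ has two half-edges. This gives the first bound in (4). For the second, let $h$ be busy, with $P_j$ acting freely through $\rho_h$. We show that both half-edges of $R$ are blocked for $Q$. Either orbit of half-edges orients all the edges of $Y_h$, and $P_j$ preserves this orientation. If no vertex of $Y_h$ had two outgoing edges, the arrows would lead to a unique vertex or end. This would be fixed by $P_j$, which is impossible for a nonabelian group acting freely. So $Y_h$ contains half-edges $\eta$ and $g\eta$ of the given orbit at one vertex $u$, with $1\ne g\in G_u$. The group $\rho_h(Q)$ fixes both, and hence fixes $g$. Thus $\eta$ is blocked.
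\end{proof}

\begin{prop}\label{count}
Let $P_1,\dots,P_r$ be a family in $N\cap\Out^0(S)$ with $r\ge1$. Suppose that every factor is active at a large vertex $v$ of rank $a$, and that there are at most $m$ open half-edges at $v$. Then
\[
r\le2(a-k)+m+1.
\]
If $r\ge2(a-k)+m$, then after shrinking one of the following holds.
\begin{enumerate}
\item All but at most one of the factors occupy half-edges at $v$.
\item The family lies in $\Out^0(S')$, where $S'$ is a blow-up of $S$ by a one-edge splitting of $G_v$, and each factor is active at a new large vertex.
\end{enumerate}
\end{prop}

\begin{proof}
Put $b=2(a-k)+m$. Since $a\ge k$ we have $b\ge m$. If (1) holds then $r\le m+1\le b+1$. By Lemma \ref{occupy}(1), this covers the case where at most one factor is outer at $v$, and in particular the case $a=2$.

We continue by induction on $a$, assuming that at least two factors are outer. First consider any application of Lemma \ref{refine} to $r'$ of the factors in which $|J|<r'$. By induction, the number of remaining factors active at a new large vertex $u$ is zero or at most $(2a_u-2+m_u)-(2k-3)$. It is nonzero for at least one $u$, and $2k-3>0$. Summing over $u$ and using Lemma \ref{refine}(3), we get $r'-|J|\le\omega+m-|J|-(2k-3)$. That is,
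\begin{equation}\label{step}
r'\le\omega+m-2k+3.
\end{equation}

Now apply Proposition \ref{alternative} to the images of the outer factors in $\Out(G_v)$.

In case (ii), discard $P_j$ and apply Lemma \ref{refine} to all the other factors, outer or not. For each $h$, their images under $\rho_h$ lie in $\wt Q$ and commute with $\rho_h(P_j)$, which contains a representative of $\phi$. So $J=\emptyset$ by (c). By (a) and (b) we have $\omega\le2a-6$. Then \eqref{step}, with $r'=r-1$, gives $r\le b-2$.

In case (i), apply Lemma \ref{refine} to the whole family. If $J$ contains every index then (1) holds. If $J$ is nonempty and omits an index, then $\omega\le2a-4$ and \eqref{step} gives $r\le b-1$. If $J=\emptyset$ then (2) holds, and \eqref{step} with $\omega\le2a-2$ gives $r\le b+1$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{products}]
If $d\ge1$, Lemma \ref{support}(2) applied to a $d$-rose gives the family of $2d$ groups $\tau_h(K)$. Proposition \ref{count} applied to the trivial splitting gives the upper bound $2(n-k)+1$. This proves (1).

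Now let $P_1,\dots,P_{2d}$ be a family in $N$, with $d\ge1$. Among all roses $S$ such that the family lies in $\Out^0(S)$ after shrinking, choose one with the most petals. By (L2), its vertex $v$ is large and every factor is active at $v$. Let $a\ge k$ be the rank of $G_v$. There are $m=2(n-a)$ half-edges, and $2(a-k)+m=2d$. So one of the two conclusions of Proposition \ref{count} holds.

Suppose it is the second. If only one vertex $u$ of $S'$ has an active factor, then $\rho_h$ is trivial on the family for all half-edges at other vertices. Lemma \ref{rose} then gives an invariant rose with vertex group $G_u$, contrary to the choice of $S$. So there are two such vertices. Their ranks $a_1,a_2$ and their valences $\nu_1,\nu_2$ in the quotient graph satisfy
\[
a_1+a_2=a\qquad\text{and}\qquad\nu_1+\nu_2\le2(n-a)+2.
\]
Applying Proposition \ref{count} at both vertices gives $2d\le2n-4k+4=2d-2k+4$. Hence $k=2$.

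To exclude this case, fix a half-edge $h$ at the $i$th vertex. By Theorem \ref{HWrank}, $\rho_h$ is injective on at most $2a_i-3$ factors. Any other factor active at this vertex has trivial image under $\rho_h$. It is then not outer, so it occupies one of the other $\nu_i-1$ half-edges. Therefore
\[
2n-4=2d\le(2a_1+\nu_1-4)+(2a_2+\nu_2-4)\le2n-6,
\]
which is absurd.

So at least $2d-1$ factors occupy half-edges of $S$. This gives $2d-1\le2(n-a)\le2d$, and so $S$ is a $d$-rose. Lemma \ref{occupy}(2) provides the required groups of twists.
\end{proof}

\section{Geometric normal subgroups}\label{section_normal}

In this section we prove Theorem \ref{main}. Let $N$ and $N'$ be as in the statement, and let $\alpha:\Gamma\to\Gamma'$ be an isomorphism between finite index subgroups of them. A family can be shrunk into any finite index subgroup. So Theorem \ref{products}(1) gives $2d(N)\le2d(N')+1$ and $2d(N')\le2d(N)+1$. Hence $N$ and $N'$ have the same depth $d\ge2$, and $n'\ge4$. The situation is now symmetric in $N$ and $N'$.

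\subsection{Twist groups are characteristic}

For an oriented $1$-rose $e$ of $F_n$ we write $\Gamma_e=\Gamma\cap\Tw(e)$, and we define $\Gamma'_{e'}$ in the same way. These groups are nonabelian by Lemma \ref{support}(2). We first show that a small overlap between two of them forces equality.

\begin{lem}\label{overlap}
If $\alpha$ sends a nonabelian subgroup $\Lambda$ of $\Gamma_e$ into $\Gamma'_{e'}$, then $\alpha(\Gamma_e)=\Gamma'_{e'}$ and $\alpha(\Gamma_{\bar e})=\Gamma'_{\bar e'}$.
\end{lem}

\begin{proof}
Let $Z$ be the centraliser of $\Lambda$ in $\Gamma$. By Lemma \ref{centraliser}(1), the group $\Gamma_{\bar e}$ is normal in $Z$. Likewise $\Gamma'_{\bar e'}$ is normal in $\alpha(Z)$, so $X=\alpha^{-1}(\Gamma'_{\bar e'})$ is normal in $Z$. Let $M=X\cap\Gamma_{\bar e}$.

If $M=1$ then $X$ centralises $\Gamma_{\bar e}$, and so $X\le\Tw(e)$ by Lemma \ref{centraliser}(2). But $X$ is nontrivial and centralises $\Lambda$, which is a nonabelian subgroup of the free group $\Tw(e)$. Hence $M\ne1$.

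Now $M$ is normal in $\Gamma_{\bar e}$ and $\alpha(M)$ is normal in $\Gamma'_{\bar e'}$. By Lemma \ref{centraliser}(2), their centralisers in $\Gamma$ and $\Gamma'$ are $\Gamma_e$ and $\Gamma'_{e'}$. This gives the first equality. Taking centralisers again gives the second.
\end{proof}

\begin{prop}\label{twists}
For every oriented $1$-rose $e$ of $F_n$ there is a unique oriented $1$-rose $\alpha_\star(e)$ of $F_{n'}$ with $\alpha(\Gamma_e)=\Gamma'_{\alpha_\star(e)}$. The map $\alpha_\star$ induces a graph isomorphism $\vX_n\to\vX_{n'}$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{centraliser}(1). Let $S$ be a $d$-rose of $F_n$, with vertex $v$, vertex group $A$, and half-edges $h_1,\dots,h_{2d}$. Let $K\le A$ be given by Lemma \ref{support}(2), and let $L\le K$ be given by Lemma \ref{generic}. After passing to a finite index subgroup of $L$, the groups $\tau_{h_i}(L)$ form a family in $\Gamma$.

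Apply Theorem \ref{products}(2) to the image of this family in $N'$. We obtain nonabelian subgroups $L_i\le L$ and a $d$-rose $S'$ of $F_{n'}$. For all but at most one $j$, we also obtain a nonabelian group $\Lambda_j\le N'$ of twists about a half-edge $h'_j$ of $S'$ that commutes with $\alpha(\tau_{h_i}(L_i))$ for all $i\ne j$. We may assume that $\Lambda_j\le\Gamma'$.

The group $Z_j=\alpha^{-1}(\Lambda_j)$ commutes with $\tau_{h_i}(L_i)$ for $i\ne j$. Every petal of $S$ has a half-edge other than $h_j$. So by Lemma \ref{centraliser}(1), $Z_j$ preserves each one-edge collapse of $S$ together with its orientation. The translation length function of $S$ is the sum of those of these collapses, and hence $Z_j\le\Out^0(S)$.

By \eqref{conj}, the group $\rho_{h_i}(Z_j)$ fixes $L_i$ pointwise for $i\ne j$. By the choice of $L$, the group $\rho_v(Z_j)$ is therefore finite. If $\phi\in Z_j\cap\ker\rho_v$, then $\rho_{h_i}(\phi)$ is inner for all $i$, and it is trivial for $i\ne j$ because it fixes $L_i$. By (L2), $\phi$ is a twist about $h_j$. Thus a finite index subgroup of $Z_j$ lies in $\Gamma_{e(h_j)}$.

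Lemma \ref{overlap} now shows that $\alpha_\star$ is defined on both orientations of the petal containing $h_j$, and sends them to the two orientations of a petal of $S'$. At most one index $j$ was omitted, so this applies to every petal of $S$.

Since $d\ge2$, every $1$-rose and every $2$-rose is a collapse of a $d$-rose. So $\alpha_\star$ is defined everywhere. The same construction for $\alpha^{-1}$ gives its inverse, and both maps send edges to edges.
\end{proof}

\subsection{Completing the proof}

The final argument is the one introduced by Ivanov \cite{Iva}.

\begin{proof}[Proof of Theorem \ref{main}]
Pairwise compatible one-edge free splittings have a common refinement \cite[Section 1]{HM}, so a clique in $\vX_n$ has at most $3n-3$ vertices. The edges of a $3$-edge-connected trivalent graph of rank $n$, such as the prism over an $(n-1)$-gon, give a clique of that size. Proposition \ref{twists} therefore implies that $n'=n$.

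By Theorem \ref{HWgraph}, the automorphism $\alpha_\star$ of $\vX_n$ is induced by some $\psi\in\Out(F_n)$. For $\phi\in\Gamma$ we have $\phi\Gamma_e\phi^{-1}=\Gamma_{\phi e}$, and so
\[
\alpha_\star(\phi e)=\alpha(\phi)\,\alpha_\star(e).
\]
Thus $\alpha(\phi)$ and $\psi\phi\psi^{-1}$ act in the same way on $\vX_n$. By Theorem \ref{HWgraph} they are equal.

An element centralising $\Gamma$ centralises every $\Gamma_e$. It fixes every vertex of $\vX_n$ by Lemma \ref{centraliser}(1), so it is trivial. Hence $\psi$ is unique. Taking $N'=N$, every automorphism and every commensuration of $N$ is conjugation by a unique element of $\Out(F_n)$, which is the first assertion.
\end{proof}

\subsection{Application to linear representations}\label{section_linear}

For a group $B$, let
\[
\mathcal H(B)=\langle B\times B,\ t\mid t(x,x)t^{-1}=(1,x)\text{ for }x\in B\rangle.
\]
Formanek-Procesi proved that $B\times1$ has virtually solvable image in every finite dimensional linear representation of $\mathcal H(B)$ \cite{FP}.

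Write $F_n=B*\langle b_1,\dots,b_{n-2}\rangle$, where $B$ has rank two and $n\ge4$. Send $(x,y)$ to the automorphism $b_1\mapsto b_1x$, $b_2\mapsto b_2y$, and send $t$ to $b_1\mapsto b_1b_2$. This defines a homomorphism $\mathcal H(B)\to\Out(F_n)$. So the kernel $N$ of a linear representation of $\Out(F_n)$ contains a twist $b_1\mapsto b_1x$ with $1\ne x\in B$. Lemma \ref{support}(1) gives $k(N)=2$, and Corollary \ref{linear} follows from Theorem \ref{main}.

\section{Normal subgroups of depth one}\label{section_sharp}

It remains to prove Theorem \ref{sharp}. Fix $n\ge4$. We will find groups of twists that rotate $\vX_n$ through large angles at its vertices, and then apply the following theorem \cite[Theorem 1.6]{CMM}. Its hypotheses are the projection axioms of Bestvina-Bromberg-Fujiwara \cite{BBF}.

\begin{thm}[Clay-Mangahas-Margalit]\label{spin}
Let a group $G$ act on a set $\mathbb Y$. Suppose we are given an invariant collection of functions $d_s:(\mathbb Y\setminus\{s\})^2\to[0,\infty)$, for $s\in\mathbb Y$, that are symmetric and satisfy the triangle inequality. Suppose that for some $\theta$:
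\begin{enumerate}
\item $\min\{d_s(x,z),d_z(x,s)\}\le\theta$ for all distinct $x,s,z$; and
\item the set $\{s:d_s(x,z)>\theta\}$ is finite for all $x,z$.
\end{enumerate}
Then there is a constant $D$ with the following property. Let $W_s\le G$ be subgroups such that $W_s$ fixes $s$, that $gW_sg^{-1}=W_{gs}$ for $g\in G$, and that $d_s(x,wx)\ge D$ for all $x\ne s$ and $1\ne w\in W_s$. Then the normal subgroup generated by the $W_s$ is isomorphic to the free product of a nonempty collection of them.
\end{thm}

\subsection{Pointed splittings}

Let $B$ be free of rank $n-1$. Define a graph $\vP(B)$ whose vertices are the pairs $(R,x)$, where $R$ is a one-edge free splitting of $B$ and $x$ is a vertex of the tree $R$. Two pairs are adjacent if they are collapses of a common free splitting with a base point. The group $\Aut(B)$ acts on $\vP(B)$ with finitely many orbits of vertices and edges.

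\begin{lem}\label{deep}
For every $D\ge2$ there is a characteristic subgroup $K\cong F_\infty$ of $B$ such that $\ad_c$ moves every vertex of $\vP(B)$ a distance at least $D$, for all $1\ne c\in K$.
\end{lem}

\begin{proof}
Genevois-Horbez proved that $\Aut(B)$ is acylindrically hyperbolic \cite{GeH}. So it has a generating set whose Cayley graph is hyperbolic, with an acylindrical and nonelementary action. For such an action, an unbounded subgroup is virtually cyclic or nonelementary. Moreover, infinite normal subgroups of nonelementary subgroups are nonelementary, and loxodromic elements have virtually cyclic centralisers \cite{Osin}.

The stabiliser of $(R,x)$ has two commuting infinite normal subgroups, namely $G_x$ and the kernel of the restriction to $G_x$. Since $B$ has rank at least three, one of them contains a nonabelian free group. So this stabiliser is bounded in the word metric. Choose finitely many orbit representatives for the vertices of $\vP(B)$. As there are finitely many orbits of edges, the elements that move one of these representatives less than $D$ all lie in some ball $\Omega$ of the word metric.

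The subgroup $\Inn(B)$ is nonelementary and normalises no nontrivial finite subgroup. Choose $t\in\Aut(B)\setminus\Inn(B)$. In this situation Hull's theorem gives a quotient of $\Aut(B)$ that is injective on $\Omega$, and in which the image of $t$ lies in the image of $\Inn(B)$ \cite[Theorem 1.5]{Hull}. The kernel is nontrivial. Being normal, it has no nontrivial element that moves any vertex less than $D$.

Let $K$ be the intersection of the kernel with $\Inn(B)=B$. It is characteristic, and it is nontrivial because $\Inn(B)$ has trivial centraliser. It meets each $G_x$ trivially, so it has infinite index in $B$ and hence infinite rank.
\end{proof}

The next lemma is a pointed version of the subfactor projections of Bestvina-Feighn \cite{BF}.

\begin{lem}\label{projection}
Let $s$ be a $1$-rose, and let $h$ be a half-edge at a vertex with stabiliser $B$. To each vertex $x\ne s$ of $\vX_n$ we can assign a nonempty set $\pi_h(x)$ of vertices of $\vP(B)$ such that:
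\begin{enumerate}
\item $\pi_h(\phi x)=\rho_h(\phi)\pi_h(x)$ for all $\phi\in\Out^0(s)$; and
\item if $x$ and $z$ are equal or adjacent, then $\pi_h(x)\cup\pi_h(z)$ has diameter at most one.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be the tree of $s$, and let $h$ run from $v$ to $v'$. Let $S'$ be a free splitting of $F_n$ in which $B$ is not elliptic. This is the case for every $1$-rose other than $s$. For a vertex $u$ of $S$, let $T_u$ be the minimal subtree of $G_u$ in $S'$. Let $\sigma$ be the nearest point projection of $T_{v'}$ to $T_v$. It is either $T_v\cap T_{v'}$ or a single point.

We claim that the tree $\sigma$ has fewer edges than the finite graph $T_v/B$. For an edge $\epsilon$ of $S'$, let $S_\epsilon$ be the subforest of $S$ spanned by the vertices $u$ with $\epsilon\subset T_u$. Let $\epsilon$ range over orbit representatives. The group $F_n$ acts freely on the edges of both trees, and transitively on the vertices and on the edges of $S$. So the total number of vertices in the forests $S_\epsilon$ is the number of edges of $T_v/B$, and their total number of edges is the number of edges of $\sigma$. A nonempty finite forest has fewer edges than vertices, which proves the claim.

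Hence some $B$-orbit of edges of $T_v$ has no member in $\sigma$. Collapsing all the other orbits gives a one-edge splitting of $B$ in which $\sigma$ becomes a vertex. When $S'$ is the tree of $x$, let $\pi_h(x)$ be the set of pointed splittings obtained in this way. Property (1) holds because the representative of $\phi$ that fixes $h$ preserves $G_v$ and $G_{v'}$.

For (2), let $S'$ be a common refinement of $x$ and $z$, and choose $p\in\sigma$. A collapse map sends minimal subtrees onto minimal subtrees, and sends $\sigma$ into the corresponding projection. So every member of $\pi_h(x)\cup\pi_h(z)$ is a collapse of $(T_v,p)$.
\end{proof}

\subsection{Angles}

We first note that $\vX_n$ is hyperbolic. The $1$-roses compatible with a given separating one-edge splitting form a set of diameter at most two in $\vX_n$, since both sides carry such $1$-roses and those on opposite sides are adjacent. Blowing up a loop at a vertex with nontrivial stabiliser shows that two compatible separating splittings are compatible with a common $1$-rose. It also shows that two compatible $1$-roses are at distance at most two. So $\vX_n$ is quasi-isometric to the free splitting graph, which is hyperbolic by Handel-Mosher \cite{HM}.

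Let $\ell_s$ be the path metric on $\vX_n\setminus\{s\}$. It takes finite values, because the link of $s$ is connected. This follows from Hatcher's theorem that the complex of sphere systems with connected complement in a connected sum of $n-1$ copies of $S^1\times S^2$, with two balls removed, is $(n-3)$-connected \cite[Section 2]{Hat}.

For $x,z\ne s$, let $d_s(x,z)$ be the $\ell_s$-diameter of the set of neighbours of $s$ that lie on a geodesic from $s$ to $x$ or from $s$ to $z$. This is the \emph{angle} at $s$. The following property of angles is well known; see Dahmani \cite{Dah}.

\begin{lem}\label{angle}
There is a constant $\theta$ such that $d_s(x,z)\le\theta$ whenever some geodesic from $x$ to $z$ avoids $s$.
\end{lem}

\begin{proof}
Let triangles be $\delta$-thin, with $\delta$ a positive integer. Choose geodesics $[s,x]$ and $[s,z]$, and a geodesic $[x,z]$ avoiding $s$. Let $p\in[s,x]$ be at distance $\delta+1$ from $s$, or let $p=x$ if $x$ is closer than this. Define $q\in[s,z]$ in the same way.

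If the Gromov product $(x|z)_s$ is at least $\delta+1$, then $p$ and $q$ are joined by a path of length at most $\delta$, which avoids $s$. Otherwise each of them is joined to $[x,z]$ by a path of length at most $\delta$ avoiding $s$, and the endpoints of these paths are at most $4\delta+2$ apart. In both cases, the neighbours of $s$ on $[s,x]$ and $[s,z]$ are at $\ell_s$-distance at most $8\delta+2$. The same argument applies to two geodesics from $s$ to the same vertex, so we may take $\theta=8\delta+2$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The functions $d_s$ on the vertices of $\vX_n$ are finite, symmetric and $\Out(F_n)$-invariant, and they satisfy the triangle inequality. If $d_s(x,z)>\theta$, then $s$ lies on every geodesic from $x$ to $z$ by Lemma \ref{angle}. There are finitely many such $s$. For each of them a geodesic from $x$ to $s$ avoids $z$, so $d_z(x,s)\le\theta$. Theorem \ref{spin} therefore applies, with a constant $D\ge2$.

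Let $K$ be given by Lemma \ref{deep}. As it is characteristic, it determines a subgroup of every free group of rank $n-1$. For a $1$-rose $s$ with half-edges $h$ and $h'$, put
\[
W_s=\tau_h(K)\times\tau_{h'}(K)\cong F_\infty\times F_\infty.
\]
Then $W_s$ fixes $s$, and $\phi W_s\phi^{-1}=W_{\phi s}$ for all $\phi\in\Out(F_n)$.

Let $1\ne w\in W_s$. After exchanging $h$ and $h'$ if necessary, $\rho_h(w)=\ad_c$ with $1\ne c\in K$. Let $x\ne s$, and let $y$ be the neighbour of $s$ on a geodesic from $s$ to $x$. By Lemma \ref{projection}, the automorphism $\ad_c$ moves each point of $\pi_h(y)$ a distance at most $\max\{1,\ell_s(y,wy)\}$. Hence
\[
d_s(x,wx)\ge\ell_s(y,wy)\ge D.
\]

By Theorem \ref{spin}, the normal subgroup $N$ generated by the $W_s$ is a free product of copies of $F_\infty\times F_\infty$. Every automorphism of one copy extends to $N$, so $\Aut N$ is uncountable. Finally, for $1\ne c\in K$, the element $\tau_h(c)\tau_{h'}(c)$ of $N$ is nontrivial and is supported on the vertex group of $s$, which has rank $n-1$.
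\end{proof}

\end{document}
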